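\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\def\R{{\mathbb R}}
\def\tr{{\rm tr}}
\def\sgn{{\rm sign}}
\def\err{{\rm err}}
\def\opt{{\rm opt}}
\def\Ot{\widetilde O}
\def\Omt{\widetilde\Omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Agnostic learning of functions of halfspaces\\ with arbitrary real inputs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
An agnostic learner must predict almost as well as the best rule in a
given class, whatever the distribution of the data. For halfspaces in
$\R^n$, the published algorithms take time exponential in $n$ unless a
margin, a special distribution or a discrete domain is assumed. In this
article, we learn every Boolean function of $k$ halfspaces to excess
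error $\epsilon$ in time $\exp\{\Ot(n^{3/4}(k/\epsilon)^7)\}$, with none
of these assumptions. The main difficulty is that the distances from the
data to a hyperplane may occupy arbitrarily many scales. We first confine
the normal vector, up to a bounded error, to a subspace of dimension
$\Ot(n^{3/4})$, at a cost that does not depend on the number of scales. We
then use Stein's identity to separate the points near the hyperplane from
the distant ones.
\end{abstract}

\section{Introduction}\label{sec.intro}

Linear classification rules are seldom exactly correct in applications.
It is then natural to ask for a predictor that competes with the best such
rule, without any model for the data. Let $(x,y)$ have an arbitrary
distribution on $\R^n\times\{-1,1\}$, and let $\err(h)=\Pr(h(x)\ne y)$.
Let $\opt_k$ be the infimum of $\err(f)$ over all rules
\begin{equation}\label{class}
f(x)=f_0\big(\sgn(\ip{w_1}{x}-t_1),\ldots,\sgn(\ip{w_k}{x}-t_k)\big),
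\end{equation}
where $f_0:\{-1,1\}^k\to\{-1,1\}$ is arbitrary. The agnostic learning
problem (Kearns, Schapire, and Sellie, 1994) is to find, from independent
examples, a predictor $h$ with $\err(h)\le\opt_k+\epsilon$. The predictor
need not have the form (\ref{class}).

Even for $k=1$ and fixed $\epsilon$, the standard solution is an
exhaustive search that takes exponential time (see Daniely, 2015). Two
special cases have recently been solved in subexponential time. Alman,
Patel, and Servedio (2026) treat noiseless labels, and Esfandiari and
Hajiaghayi (2026) treat inputs in $\{0,1\}^n$. The following example shows
what is different when real inputs and noisy labels occur together.

\begin{ex}\label{ex.scales}
Suppose that $\log|\ip wx|$ is spread over a very long interval. Let $y$
be a fair coin when $|\ip wx|$ exceeds its median, and let
$y=\sgn\ip wx$ otherwise. Then $\opt_1=1/4$.
\end{ex}

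\noindent A change of coordinates can always give a margin to a fraction
of order $1/n$ of the points, and the noiseless algorithms start from
these points. In Example~\ref{ex.scales}, their labels may be pure noise.
The informative points lie many scales below, and the learner has to get
there without help from the labels. Our aim is to show that this can be
done at a cost much smaller than that of finding $w$.

\begin{thm}\label{thm.main}
Let $0<\epsilon,\delta<1/2$ and $k/\epsilon\le n^{1/10}$. There is a
randomized algorithm which, for every distribution on
$\R^n\times\{-1,1\}$, returns with probability at least $1-\delta$ a
predictor $h$ with $\err(h)\le\opt_k+\epsilon$. The number of examples,
the running time and the time needed to evaluate $h$ are at most
\[
\exp\{\Ot(n^{3/4}(k/\epsilon)^7)\}\cdot{\rm poly}(\log(1/\delta)).
\]
\end{thm}

\noindent In particular, any fixed number of halfspaces can be learned to
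any fixed accuracy in time $2^{\Ot(n^{3/4})}$. The time remains
$2^{n^{1-\Omega(1)}}$ when $k/\epsilon\le n^{1/29}$.

Earlier methods and standard tools are collected in
Section~\ref{sec.review}. Section~\ref{sec.method} describes the method
and reduces Theorem~\ref{thm.main} to three propositions, which are proved
in Sections~\ref{sec.env} and~\ref{sec.regular}.
Section~\ref{sec.discussion} discusses what remains open.

\section{Reviews of Halfspace Learning Methods}\label{sec.review}

\subsection{Preliminary}

We append a constant coordinate to $x$, so that all halfspaces are
homogeneous, and continue to call the dimension $n$. On a finite sample,
a small change of the intercepts makes every $\ip{w_j}x$ nonzero without
changing $f$. We assume throughout that $n$ is large. The symbols $\Ot$
and $\Omt$ hide fixed powers of $\log n$. We write $|\cdot|$ for the
Euclidean norm, $\|\cdot\|_F$ for the Frobenius norm, and $S(a)=a^TSa$
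for a symmetric matrix $S$. Averages and proportions over a finite set
$C$ of sample points are denoted by $E_C$ and $\Pr_C$.

Since the inputs are arbitrary real vectors, time is counted in real
arithmetic. Square roots, Gaussian draws and eigendecompositions of
symmetric matrices are taken as primitives of polynomial cost.

\subsection{Earlier algorithms}

Kalai, Klivans, Mansour, and Servedio (2008) learn halfspaces
agnostically under special distributions by $L_1$ polynomial regression.
Shalev-Shwartz, Shamir, and Sridharan (2011) allow any distribution but
require a margin. Low-degree polynomials alone cannot remove these
assumptions, because an intersection of two halfspaces may have threshold
degree $\Omega(n)$ (Sherstov, 2013). Polynomial time is ruled out under
standard assumptions (Daniely, 2016; Tiegel, 2023).

For noiseless labels, Alman, Patel, and Servedio (2026) learn the class
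(\ref{class}) in time $2^{\sqrt n(\log n)^{O(k)}}$. Lu (2026) obtains
$2^{O(\sqrt n)}$ for intersections of two halfspaces. Both combine the
Forster transform with a Gaussian vector that happens to be correlated
with the unknown normal, and we use these two devices as well. For
arbitrary labels on $\{0,1\}^n$, Esfandiari and Hajiaghayi (2026) obtain
$2^{O(n/\log\log n)}$. Their method allows $k=n^{1-\Omega(1)}$, but it
relies on exact coincidences between coordinates of different examples.

\subsection{Standard tools}

We will use the following known facts.
\begin{enumerate}
\item[(F1)] Given finitely many nonzero points in $\R^n$, a randomized
algorithm finds, with high probability and in time polynomial in $n$ and
the number of points, a subspace of some dimension $d\ge1$ containing at
least a fraction $d/n$ of them, and an isomorphism $A$ from it to $\R^d$,
with the following property. Over the points of the subspace,
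$x'=\sqrt d\,Ax/|Ax|$ satisfies $I/2\preceq E[x'x'^T]\preceq2I$
(Diakonikolas, Tzamos, and Kane, 2023, Proposition 7.1).
\item[(F2)] A sum of independent positive semi-definite $d\times d$
matrices of norm at most $b$, with expectation $\Sigma\preceq2I$, is within
$t\le1$ of $\Sigma$ in operator norm, except with probability
$2de^{-\Omega(t^2/b)}$ (Tropp, 2012).
\item[(F3)] With probability at least $1/2$, a sample of size
$O((v/\beta)\log(2/\beta))$ meets every set of probability at least
$\beta$ in a class of VC dimension $v$ (Haussler and Welzl, 1987; Blumer
{\it et al.}, 1989).
\item[(F4)] For $0<\alpha,\gamma\le1/2$, some polynomial of degree
$D=O(\gamma^{-1}\log(2/\alpha))$ is bounded by $1$ on $[-1,1]$ and is
within $\alpha$ of $\sgn(t)$ for $\gamma\le|t|\le1$ (Diakonikolas {\it et
al.}, 2010). Its coefficients are at most $e^{O(D)}$ in absolute value.
\item[(F5)] An event of probability at least $1/2$ under $N(v,\sigma^2I)$
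has probability at least $\frac14e^{-|v|^2/\sigma^2}$ under
$N(0,\sigma^2I)$. This follows from the Cauchy--Schwarz inequality.
\end{enumerate}

\section{Learning with Guided Runs}\label{sec.method}

\subsection{Guided runs and their cost}

Fix unlabeled points $x_1,\ldots,x_M$. Our basic algorithm draws one of
them, $X$, uniformly at random, and maintains a set of sample points
containing $X$, called the {\it cell}. It can make random draws. It can
also {\it split} the cell, which means that it partitions the cell and
keeps the part containing $X$. The {\it history} consists of the draws and
the successive cells. Every action depends on $X$ only through the
history.

The algorithm sees neither the labels nor the target $f$. To analyze it,
we imagine a {\it guide} who knows $f$ and the history.

\begin{defn}
In a guided run, the guide may condition each draw on an event of its
choice. If the event has probability $\pi$, the cost is $\log(1/\pi)$. A
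split that keeps a fraction $\pi$ of the cell also costs $\log(1/\pi)$.
\end{defn}

\noindent In a guided run, $X$ is still uniform on the current cell given
the history. Hence the expected cost of a split is the entropy of the
partition, and the cell averages of any fixed function form a martingale.
The guide can {\it name} one of $L$ alternatives at cost $\log L$, by
conditioning a uniform draw. The choice of the next operation and of its
discrete parameters is always made in this way. We charge at least $1$ for
each operation, and each operation takes time ${\rm poly}(M,n)$.

\subsection{The envelope subspace and a two-stage method}\label{sec.round}

We treat one halfspace $\sgn\ip wx$ at a time, in {\it rounds}. A round
starts by applying (F1) to the cell, then to the points left over, and so
on, and splitting into the resulting pieces. Each piece takes at least a
fraction $1/n$ of what remains. Thus the index of the piece containing $X$
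has mean at most $n$ and entropy $O(\log n)$.

Let $C$ be the piece obtained. For the rest of the round, $x$ denotes the
normalized vector in (F1), and $w$ is transformed accordingly, so that
\[
|x|^2=d\le n,\qquad I/2\preceq E_C[xx^T]\preceq2I .
\]
Put $\eta=1/2000$ and $m_0=n^{-1/4}$. Call a set $S\subseteq C$ {\it
light} if $E_C[1_Sxx^T]\preceq(\eta/8)I$. Call it {\it nearly light} if it
becomes light after deleting a subset of $\Pr_C$-measure at most $m_0$. By
taking traces, $C$ is not nearly light. Order $C$ by decreasing
$|\ip wx|$, and let $T$ be the shortest initial segment that is not nearly
light. Rescale $w$ so that
\[
|\ip wx|\ge1\ \mbox{ on } T,\qquad |\ip wx|\le1\ \mbox{ on } C\setminus T.
\]
After this rescaling there is no bound on $|w|$.

\begin{defn}
An envelope subspace is a subspace $K\subseteq\R^d$ of dimension
$\Ot(n^{3/4})$ with ${\rm dist}(w,K)\le C_0$, where $C_0$ is an absolute
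constant.
\end{defn}

The set $T$ is chosen to serve two purposes. It is within one point of
being nearly light, which makes an envelope affordable. It is not nearly
light, which makes some of its points detectable.

\begin{prop}\label{prop.env}
An envelope subspace can be obtained from $C$ at cost $\Ot(n^{3/4})$,
without any split.
\end{prop}

\begin{prop}\label{prop.enrich}
There are a number $t_0=\Omt(1)$, depending only on $n$, and a guided run
starting from $C$, with the following property. Let $u$ be the probability
that its final cell $U$ satisfies $\Pr_U(T)\ge t_0$. Then
$u=\Omt(n^{-1/4})$, and the expected cost of the run is $\Ot(n^{3/4}u)$.
\end{prop}

The first stage of a round is the run of Proposition~\ref{prop.enrich}. If
it ends with $\Pr_U(T)\ge t_0$, we pay for an envelope and enter the
second stage, which is described next. There the guide may {\it accept} a
cell. It then attaches to the cell an affine function $\ell$, bounded by
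$1$ on $\{|x|^2\le n\}$, which the algorithm does not need to know.

\begin{prop}\label{prop.sep}
Let $n^{-1/5}\le\alpha\le1/2$. Suppose that $\Pr_U(T)\ge t_0$ and that an
envelope subspace is known. There is a guided run starting from $U$, of
expected cost $\Ot(n^{3/4}\alpha^{-6})$, such that
\[
\Pr(\mbox{accept})\ge t_0/2,\qquad
\Pr\big(\mbox{accept and }\ell(X)\,\sgn\ip wX<\gamma\big)\le\alpha t_0/2,
\]
where $\gamma=\Omt(\alpha^{5/2}n^{-1/2})$ depends only on $n$ and $\alpha$.
\end{prop}

\noindent If a round ends without acceptance, a new round starts from the
current cell.

\subsection{Proof of Theorem~\ref{thm.main}}

Fix $f$ in (\ref{class}) and put $\alpha=\epsilon/k$. Given the earlier
history, let $\pi\ge ut_0/2$ be the probability that a round accepts. By
the three propositions, the expected cost of the round is at most
$\pi\cdot\Ot(n^{3/4}\alpha^{-6})$. The probability that it accepts with
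$\ell(X)\,\sgn\ip wX<\gamma$ is at most $\alpha\pi$. Since $\pi$ is bounded
below, some round accepts almost surely, and the sum of $\pi$ over the
rounds has expectation $1$. Thus one halfspace has expected cost
$\Ot(n^{3/4}\alpha^{-6})$ and failure probability at most $\alpha$.

Treat the $k$ halfspaces in succession, each starting from the cell
accepted for the previous one. By Markov's inequality, the total cost is
at most $r=\Ot(n^{3/4}(k/\epsilon)^7)$, except with probability
$\epsilon$. On the final cell $C_*$ we have affine functions
$\ell_1,\ldots,\ell_k$, each in its own known normalized coordinates.
Apply the polynomial of (F4) to each $\ell_j$, and insert the results into
the multilinear extension of $f_0$. This gives a polynomial $\widehat f$
with $|\widehat f|\le1$ on $C_*$. The multilinear extension is
$1$-Lipschitz in each variable, so
\begin{equation}\label{approx}
E\big|f(X)-1_{\{{\rm cost}\le r\}}\widehat f(X)\big|\le3k\alpha+\epsilon=4\epsilon .
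\end{equation}
Regard $\widehat f$ as a polynomial in the at most $kn$ normalized
coordinates, each divided by $\sqrt n$. Its degree is
$\Ot(k\sqrt n\,\alpha^{-5/2})$. After enlarging the logarithmic factor in
$r$, both its coefficients and the number of possible monomials are at
most $e^r$.

We now remove the guide. Run the algorithm unguided for at most $r$
operations, choose a monomial uniformly at random, and let $h$ be that
monomial on the final cell and $0$ elsewhere. If the run does not finish,
or an operation is undefined, let $h=0$. This is a random {\it feature}
with values in $[-1,1]$. In the guided run,
\[
\bar f(x):=E\big[1_{\{{\rm cost}\le r\}}\widehat f(X)\,\big|\,X=x\big]
=E\Big[1_{\{{\rm cost}\le r\}}\frac{M}{|C_*|}1_{C_*}(x)\widehat f(x)\Big].
\]
The likelihood ratio of guided to unguided histories, multiplied by
$M/|C_*|$, is at most $e^{\rm cost}$. Hence $\bar f=E[c\,h]$ under the
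unguided law, for a random coefficient $|c|\le e^{3r}$.

Draw $\nu=\lceil e^{6r}/\epsilon^2\rceil$ independent features, and let
$\mathcal G=\{\sum_jb_jh_j:\sum_j|b_j|\le e^{3r}\}$. At each point, the
average $\nu^{-1}\sum_jc_jh_j$ has mean $\bar f$ and variance at most
$\epsilon^2$. By (\ref{approx}),
\begin{equation}\label{approx2}
E\min_{g\in\mathcal G}\frac1M\sum_{i=1}^M|f(x_i)-g(x_i)|\le5\epsilon .
\end{equation}
The construction of $\mathcal G$ uses neither $f$ nor any label.

To predict at a new point $x$, take $M/2$ training examples, $M/2-1$
further examples, and $x$ itself. Shuffle these $M$ points and construct
$\mathcal G$. As in Kalai {\it et al.} (2008), find $g\in\mathcal G$
minimizing the average of $|y-g|$ over the training half by linear
programming. Output $\sgn(g(x)-t)$, with $t$ uniform on $[-1,1]$. This is
wrong with probability at most $|y-g(x)|/2$.

Pair the two halves. Given the unordered pairs and the features, the
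assignment within each pair is uniform. Symmetrization and contraction
therefore bound the expected supremum over $\mathcal G$ of the difference
between the two average losses by $O(e^{3r}\sqrt{\log(2\nu)/M})$. This is
at most $\epsilon$ for some $M=e^{O(r)}$. By (\ref{approx2}) and the
exchangeability of the second half, $E|y-g(x)|\le2\,\err(f)+6\epsilon$.

Thus the predictor obtained by storing the examples and the random choices
has expected error at most $\opt_k+3\epsilon$. By Markov's inequality, its
error is at most $\opt_k+4\epsilon$ with probability at least $\epsilon/3$.
Repeat $O(\epsilon^{-1}\log(1/\delta))$ times, select on a validation
sample, and divide $\epsilon$ by a constant. \qed

\section{The Construction of the Envelope}\label{sec.env}

In this section $v_1,\ldots,v_N$ are known vectors, with $n\le N\le n^2$.
For an index set $B$ and for weights $\omega_i$, write
\[
\|u\|_B^2=\sum_{i\in B}\ip u{v_i}^2,\qquad
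\|u\|_\omega^2=\sum_i\omega_i\ip u{v_i}^2 .
\]

\subsection{Regression with outliers of arbitrary size}

Our first lemma alternates between regression and reweighting, as in
Bhatia, Jain, and Kar (2015). The weights are chosen under a spectral
constraint, as is usual in robust estimation (Cheng, Diakonikolas, and Ge,
2019). Only the actual set of outliers has to be well behaved.

\begin{lem}\label{lem.decode}
Let $W\subseteq B$, and let $\mathcal E$ be a subspace on which
$\|f\|_W^2\le3\eta\|f\|_B^2$. Given only $B$, $\mathcal E$ and a coset
$u+\mathcal E$, one can compute in polynomial time a vector $q$ and
weights $\omega\in[0,1]^B$ such that
\[
\|f\|_\omega^2\ge\tfrac12\|f\|_B^2\quad(f\in\mathcal E),\qquad
\|q-u\|_B+\|u\|_\omega=O(\|u\|_{B\setminus W}).
\]
\end{lem}

\begin{proof}
Put $U=B\setminus W$ and $e=\|u\|_U$. Call $\omega$ admissible if it
satisfies the first inequality and its nonzero entries are at least
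$1/10$.

For any $q$, we can find an admissible $\omega$ with
$\|q\|_\omega\le2\|q\|_U$. Try each $\theta$ among $0$ and the numbers
$|\ip q{v_i}|$. Force $\omega_i=0$ when $|\ip q{v_i}|>\theta$, and minimize
$\|q\|_\omega^2/\theta^2$ subject to $\|f\|_\omega^2\ge0.9\|f\|_B^2$ on
$\mathcal E$. (For $\theta=0$ the objective is $0$.) In a basis that is
orthonormal for $\|\cdot\|_B$, this is a semi-definite program with bounded
data. Solve it with additive error $1/10$ in the objective and the
constraint, replace the weights below $1/10$ by $0$, and keep the best
admissible result. When $\theta=\max_{i\in U}|\ip q{v_i}|$, the indicator of
$U$ is feasible and $\theta\le\|q\|_U$, which proves the claim.

Given an admissible $\omega$, let $q$ minimize $\|\cdot\|_\omega$ on
$u+\mathcal E$, and let $\omega'$ be the weights found for this $q$. For
$f=q-u\in\mathcal E$, splitting the inner product over $U$ and $W$ gives
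\[
\tfrac12\|f\|_B^2\le\|f\|_\omega^2=-\ip uf_\omega
\le\big(e+\sqrt{3\eta}\,\|u\|_\omega\big)\|f\|_B .
\]
Consequently,
\[
\|u\|_{\omega'}\le2\|q\|_U+\|f\|_B\le2e+3\|f\|_B\le8e+\tfrac14\|u\|_\omega .
\]
Iterate from $\omega=1$. The quantity $\|u\|_\omega$ is at least halved in
each iteration while it exceeds $32e$, and afterwards it stays at most
$32e$. It is always either $0$ or within a factor $4\sqrt N$ of one of the
$N$ numbers $|\ip u{v_i}|$. Hence $O(N\log N)$ iterations suffice. The
first display then bounds $\|q-u\|_B$.
\end{proof}

\subsection{Descending through the scales}

Lemma~\ref{lem.decode} needs the coset of the target exactly, and naming
it could take arbitrarily many bits. The next proposition shows that a
polylogarithmic cost per missing dimension is enough.

\begin{prop}\label{prop.descent}
Suppose that $\sum_iv_iv_i^T=I$. Let $G$ be an index set and $w$ a vector,
both known only to the guide, with $\|w\|_G\le1$. Let $F$ be a known
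subspace of codimension $\kappa$ on which $\|f\|_{G^c}^2\le\eta|f|^2$. At
cost $\Ot(\kappa+1)$, one can obtain weights $\omega$ such that
$\|w\|_\omega=O(1)$ and $\|f\|_\omega^2\ge|f|^2/3$ on $F$.
\end{prop}

\begin{proof}
We shrink a set $B\supseteq G$, starting from all the indices. Let
$Q=F^\perp$. For $a\in Q$, let $u_B(a)$ minimize $\|\cdot\|_B$ on $a+F$.
Define matrices $S_B,Z_B$ on $Q$ and vectors $z_i\in Q$ by
\[
S_B(a)=\|u_B(a)\|_B^2,\qquad \ip{z_i}a=\ip{v_i}{u_G(a)},\qquad
Z_B=\sum_{i\in B}z_iz_i^T .
\]
The algorithm knows $u_B$ and $S_B$, but not the $z_i$. For $f\in F$,
\[
|\ip{u_G(a)}f_B|=|\ip{u_G(a)}f_{B\setminus G}|
\le\sqrt{2\eta}\,\|u_G(a)\|_B\|f\|_B .
\]
It follows that
\begin{equation}\label{compare}
Z_G=S_G\preceq S_B\preceq Z_B\preceq2S_B\preceq2I .
\end{equation}

{\it The invariant.} Put $L=N^{10(\lceil\log_2N\rceil+2)}$, so that
$\log L=O(\log^2n)$. Let $P_s$ project onto the eigenvectors of $S_G$ with
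eigenvalues at most $s$. The guide keeps a scale $\sigma\le1$, which is a
power of $2$, such that
\begin{equation}\label{invariant}
G\subseteq B,\qquad |P_sz_i|^2\le Ls\quad
\mbox{for all $i\in B$ and all powers of two $s\in[\sigma,1]$.}
\end{equation}
This holds initially with $\sigma=1$. Expanding in eigenvectors, it gives
$z_i^T(S_G+\sigma I)^{-1}z_i\le3NL$ for $i\in B$. Hence
\begin{equation}\label{upper}
Z_B\preceq L'(S_G+\sigma I),\qquad L'=3N^2L .
\end{equation}

{\it One step.} We describe how to pass from $\sigma$ to a smaller scale
$\sigma'$. Put $\rho=L^3\sigma$ and $P=P_{\sigma'}$, and let $V$ be the
range of $P$. Let $g$ be the number of eigenvalues of $S_G$ in
$(\sigma',N^2\rho]$. Decompose $Q=Q_-\oplus Q_+$ according to whether the
eigenvalues of $S_B$ are at most $\rho$ or exceed $\rho$. The guide names
$\dim Q_-$, which is at most $\dim V+g$ by (\ref{compare}). Define
$y_i\in Q_+$ by
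\[
\ip{y_i}{S_B^{1/2}a}=\ip{v_i}{u_B(a)}\qquad(a\in Q_+),
\]
so that $\sum_{i\in B}y_iy_i^T=I$. Put
\[
\tau(W)=\sum_{i\in W}|y_i|^2,\qquad
W_j=\{i\in B:|Pz_i|^2>N^{10j}\sigma'\}\quad(j\ge0).
\]
The sets $W_j$ avoid $G$, because $z_iz_i^T\preceq S_G$ for $i\in G$. There
are two kinds of steps.

A {\it long step} may go to any $\sigma'$ for which $g=0$ and
$\tau(W_0)\le\eta$. In this case put $j=0$ and $D=\emptyset$.

A {\it short step} goes to $\sigma'=\sigma/2$ and is always allowed. Since
$\tau(W_0)\le N$, some $j\le\lceil\log_2N\rceil$ satisfies
$\tau(W_j)\le2\tau(W_{j+1})+1$. Sample each $i\in W_j$ with probability
$\min(1,C_1|y_i|^2\log N)$, for a large constant $C_1$, and reweight by the
inverse probabilities. By (F2), there is a set $D$ with
\begin{equation}\label{D}
|D|=O\big((1+\tau(W_{j+1}))\log N\big)
\end{equation}
whose reweighted sum is within $\eta$ of $\sum_{W_j}y_iy_i^T$. The guide
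names $D$.

In both cases, let
\[
Q_0=\{a\in Q_+:\ip{y_i}{S_B^{1/2}a}=0\mbox{ for all }i\in D\},\qquad
\mathcal E=F\oplus Q_0 .
\]
Then $\|u_B(a)\|_{W_j}^2\le\eta S_B(a)$ on $Q_0$, and
$\|f\|_{W_j}^2\le2\eta\|f\|_B^2$ on $F$. The spaces $F$ and $u_B(Q_0)$ are
orthogonal for $\|\cdot\|_B$. Hence $\mathcal E$ and $W_j$ satisfy the
hypothesis of Lemma~\ref{lem.decode}.

{\it Locating the scale.} If $D\ne\emptyset$, the algorithm will need a
number $\widehat\rho\in[\rho,2\rho]$. In this case the step is short and
$W_0\ne\emptyset$. Let $\lambda$ be the $(\dim V)$-th smallest eigenvalue
of $S_B$. We claim that $\sigma/L^2\le\lambda\le NL\sigma$. The upper bound
follows from (\ref{invariant}). Suppose that $\lambda<\sigma/L^2$, and let
$a$ be a unit vector in the span of the lowest $\dim V$ eigenvectors of
$S_B$. Then $a'=a-Pa$ satisfies $S_G(a')\le\lambda$ and
$\sigma|a'|^2\le2\lambda$. By (\ref{compare}) and (\ref{upper}),
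\[
Z_B(Pa)\le2Z_B(a)+2Z_B(a')\le10L'\lambda<\sigma'/2,\qquad |Pa|^2\ge1/2 .
\]
So $P$ maps this span onto $V$, and $Z_B<\sigma'$ on the unit sphere of
$V$. This contradicts $W_0\ne\emptyset$. The guide can therefore name
$\widehat\rho$, as an eigenvalue of $S_B$ times a power of $2$, at cost
$O(\log n)$.

{\it Guessing a coset.} Give $Q$ the Euclidean norm
$[a]^2=|a_-|^2+S_B(a_+)/\widehat\rho$. In this norm, let $Y$ be the
orthogonal complement of $Q_0$, and let $\Pi$ be the projection onto $Y$.
If $D=\emptyset$, then $Y=Q_-$ and the algorithm does not use
$\widehat\rho$, which we take to be $\rho$ in the analysis. For $a\in V$ we
have $\rho|a_+|^2\le S_B(a)\le NL\sigma|a|^2\le\rho|a|^2/2$. Therefore
\[
|a|^2/2\le[\Pi a]^2\le2|a|^2\quad(a\in V),\qquad \dim Y-\dim V\le g+|D| .
\]
Draw a standard Gaussian vector $\widehat a\in Y$. Write
$\widehat a=\Pi a+e$, with $a\in V$ and $e$ orthogonal to $\Pi V$. The
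vectors $a$ and $e$ are independent, and the covariance of $a$ lies between
$I/2$ and $2I$ on $V$. The guide conditions on
\[
S_B(e)\le\sigma',\qquad |a|\le N,\qquad
|\ip a{z_i}|\ge N^{-2}|Pz_i|\ \mbox{ for all } i .
\]
The last two conditions hold with probability $1-O(1/N)$. In a long step,
$e=0$. In a short step, $S_B(e)\le4L^3\sigma'[e]^2$. Hence the cost is
$O(1+(g+|D|)\log L)$.

The vector $u=u_G(a)+u_B(e)$ lies in the known coset
$\widehat a+\mathcal E$. Put $b^2=N^{10j}\sigma'$. Then
$|\ip u{v_i}|\le2Nb$ on $B\setminus W_j$, and $|\ip u{v_i}|\ge N^3b/2$ on
$W_{j+1}$. Lemma~\ref{lem.decode} recovers all these values within
$O(N^{3/2}b)$. Delete the indices with the largest recovered absolute
values, where the guide names how many. In this way we delete all of
$W_{j+1}$ and nothing outside $W_j$. This gives (\ref{invariant}) at scale
$\sigma'$. For a long step we use here that $P_s=P$ for
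$s\in[\sigma',\sigma]$.

{\it The total cost.} Let $B'$ be the set left after the step, and define
its gain by
\[
\Delta=\log\det(S_B+\rho I)-\log\det(S_{B'}+\rho I).
\]
Since $S_{B'}(a)\le\|u_B(a)\|_{B'}^2$, concavity of $\log\det$ gives
\begin{equation}\label{gain}
\Delta\ge\tau(B\setminus B')/2 .
\end{equation}
Consider the potential
$\Psi=\log\det(S_B+\rho I)-\log\det(S_G+\rho I)\ge0$, which is initially at
most $1$. The deletion lowers it by $\Delta$. We then replace $\rho$ by
$\rho'=L^3\sigma'$. If $\lambda\le\mu$ are corresponding eigenvalues of
$S_G$ and $S_{B'}$, then $\mu\le L'(\lambda+\sigma')$ by (\ref{upper}).
This pair changes $\Psi$ by
\[
\log\frac{\mu+\rho'}{\lambda+\rho'}-\log\frac{\mu+\rho}{\lambda+\rho}.
\]
The change is at most $\mu/\rho'\le N^{-2}$ if $\lambda\le\sigma'$, at most
$\rho/\lambda\le N^{-2}$ if $\lambda>N^2\rho$, and at most $\log L'$ in any
case. Each eigenvalue of $S_G$ is counted in $g$ for $O(\log L)$ steps,
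since every step at least halves $\sigma$. Over any $t$ initial steps we
therefore have
\begin{equation}\label{total}
\sum g=O(\kappa\log L),\qquad \sum\Delta\le1+O(\kappa\log^2L)+t/N .
\end{equation}

Let $a_w$ be the projection of $w$ onto $Q$, and put
$\sigma_*=\min(1,|a_w|^{-2})$. We proceed in phases until
$\sigma\le\sigma_*$. A phase takes a long step to the smallest allowed
$\sigma'\ge\sigma_*/2$, if there is one, and then takes
$\lceil\log_2L\rceil+2$ short steps.

Consider a phase, other than the last, in which every step has $g=0$. Let
$\sigma_1$ be the scale just before its short steps. A long step to
$\sigma_1/2$ was not allowed. So, at the start of the phase, the set
$\{i\in B:|Pz_i|^2>\sigma_1/2\}$ had $\tau>\eta$. By (\ref{invariant}), this
set is deleted during the phase. The gain of a deletion only increases
when $\rho$ decreases. Hence (\ref{gain}), applied with the initial $\rho$
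to all the deletions of the phase together, shows that its gains total at
least $\eta/2$. By (\ref{total}), there are $\Ot(\kappa+1)$ phases and
steps. By (\ref{D}), (\ref{gain}) and (\ref{total}), their total cost is
$\Ot(\kappa+1)$.

{\it The last step.} Now $S_B(a_w)\le2L'$ by (\ref{upper}). At cost
$O((\kappa+1)\log L)$, the guide names a point $\widehat a$ of a grid in
eigencoordinates of $S_B$ such that $S_B(\widehat a-a_w)\le1$. Apply
Lemma~\ref{lem.decode} with $\mathcal E=F$, $W=B\setminus G$ and
$u=w+u_B(\widehat a-a_w)\in\widehat a+F$. Since $\|u\|_G\le2$ and
$\|u-w\|_B\le1$, the resulting weights have both required properties.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.env}}

The set $T$ is the union of a light set, a set of measure at most $m_0$,
and one further point. Draw $N=\Theta(n\log n)$ points from $C$, with a
large implied constant. By (F2) and Markov's inequality, the following
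hold together with probability at least $1/2$, and the guide conditions on
them. The empirical second moment lies between $I/4$ and $4I$. The light
set contributes at most $(\eta/4)I$ to it. At most $10m_0N+1$ distinct
points are drawn from the rest of $T$.

The guide names these last points. Let $F$ be their annihilator, which has
codimension $\kappa=\Ot(n^{3/4})$, and let $G$ index the draws outside $T$.
Divide the sample vectors by $\sqrt N$ and whiten them. Since
$|\ip wx|\le1$ outside $T$, Proposition~\ref{prop.descent} applies. Let $K$
be spanned by the eigenvectors of $\sum_i\omega_iv_iv_i^T$ with eigenvalues
below $1/3$. Then $K\cap F=\{0\}$, so $\dim K\le\kappa$. Moreover,
${\rm dist}(w,K)^2\le3\|w\|_\omega^2=O(1)$. Undoing the whitening changes
distances by a factor of at most $2$. \qed

\section{Estimation in Regular Cells}\label{sec.regular}

We keep the coordinates of Section~\ref{sec.round}, so that $|x|^2\le n$.
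For a cell $A$ with mean $a$ and covariance $\Sigma$, put
\[
y=(I+\Sigma)^{-1/2}(x-a),\qquad \Omega=E_A[yy^T].
\]
Then $E_Ay=0$, $\Omega\prec I$ and $|y|^2\le4n$. Labels play no role in
this section.

\subsection{Regular cells}

\begin{defn}
Let $1\le s\le n$. A cell $A$ is $s$-regular if
\begin{enumerate}
\item[{\rm(R1)}] $\|E_A[\psi\,(yy^T-\Omega)]\|_F^2\le(n/s)E_A\psi^2$ for
every function $\psi$ on $A$;
\item[{\rm(R2)}] $\Pr_A(|\ip y{y'}|\ge t)\le2e^{-st^2/n^2}$ for every fixed
point $y'$ of the cell and every $t\ge n/\sqrt s$.
\end{enumerate}
\end{defn}

The next lemma trades entropy against covariance, in the spirit of Eldan
(2020).

\begin{lem}\label{lem.regular}
Every cell can be partitioned in polynomial time into $s$-regular cells,
with entropy $O(s\log^2n)$.
\end{lem}

\begin{proof}
Let $\Phi(A)=\log\det(I+\Sigma)\in[0,n]$. It suffices to divide any
irregular cell in two so that the expected decrease of $\Phi$ is at least a
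constant times $n/(s\log^2n)$ times the entropy of the division. The lemma
then follows by recursion.

If $y$ has mean $\mu$ and second moment $\Omega+\Delta$ on a part, then
passing to that part changes $\Phi$ by $\log\det(I+\Delta-\mu\mu^T)$. This
is at most $\tr\Delta-|\mu|^2$. On the larger of two parts,
$-I\prec\Delta\preceq I$, so the change is also at most
$\tr\Delta-\|\Delta\|_F^2/4$. The expectation of $\Delta$ is $0$. A division
with a part of measure $\beta$ has entropy at most $\beta\log(e/\beta)$.

If (R2) fails, one of the sets $\{\pm\ip y{y'}\ge t\}$ has measure
$\beta>e^{-st^2/n^2}$. On it, $|\mu|^2\ge t^2/(4n)$. The expected decrease
is at least $\beta t^2/(4n)$, and the entropy is at most $2\beta st^2/n^2$.

If (R1) fails, the covariance operator of $yy^T$ has an eigenvector $H$
with $\|H\|_F=1$ and eigenvalue $\lambda>n/s$. The function
$\psi=\ip H{yy^T-\Omega}$ has mean $0$ and second moment $\lambda\ge1$, and
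it is $O(n)$. Hence some set $\{\pm\psi\ge t\}$, with $t>0$, has a measure
$\beta$ for which $\beta t^2$ is at least a constant times
$\lambda/\log n$. Dividing along this set has entropy $O(\beta\log n)$. The
larger part has $\|\Delta\|_F\ge\beta t$, so the expected decrease is at
least $\beta^2t^2/8$. This is enough.
\end{proof}

\subsection{Estimation of the Stein vector}

Put $J=\lceil10\log n\rceil$. Let $H$ be the distribution function whose
density is proportional to $(\sin t/t)^{2J}$, and let
$\varphi(t)=\min(1,2/|t|)^{2J}$. The normalizing constant of the density
lies between $1/\pi$ and $J$. From
$\sin t/t=\frac12\int_{-1}^1e^{iut}du$, every derivative of $\sin t/t$ is
bounded by $\min(1,2/|t|)$. It follows that
\begin{equation}\label{H}
|H^{(j)}|\le(2J)^j\varphi\quad(j\ge1),\qquad H'(t)\ge1/7\quad(|t|\le1/J).
\end{equation}
For $t\ge4$, each of $\varphi(\pm t)$, $H(-t)$ and $1-H(t)$ is at most
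$n^{-10}$.

For an affine function $p=p_0+\ip vy$ on a cell $A$, define
\begin{equation}\label{stein}
S=E_A[H(p)\,y]-c\,\Omega v,\qquad c=E_AH'(p).
\end{equation}
By Stein's identity, $S$ vanishes when $y$ is Gaussian. Blanchard {\it et
al.} (2006) use such vectors to find non-Gaussian directions. Here $v$ is
unknown, and we estimate $S$ from a very noisy guess of $v$.

\begin{lem}\label{lem.stein}
Fix a constant $b\ge0$. Let $A$ be $s$-regular, let $p_0$ be known, and
suppose that $|p_0|,|v|\le n^3$. Let $\mu\le1$ satisfy
\[
\mu\ge E_A\varphi(p),\qquad \mu\ge n^{-1/4}\log^{-b}n,\qquad
s\ge n^{3/4}\mu\log^{-b}n .
\]
At cost $\Ot(1+n^{3/4}|v|^2)$, one can obtain $c$ within $n^{-10}$, and a
vector $\widehat S$ with $|\widehat S-S|^2\le\mu\log^{-b}n$.
\end{lem}

\begin{proof}
The guide names $c$ to the stated accuracy. Let
$\Gamma=n^{1/4}\log^{-b'}n$, where $b'$ is a large constant depending on
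$b$, and let $\sigma^2=\Gamma/n$. Draw $g\sim N(0,\sigma^2I)$. By (F5), it
suffices to succeed with probability $1/2$ when $g=v+\sigma\xi$ and $\xi$
is standard Gaussian.

Following Stefanski (1989), we cancel the noise by adding imaginary noise.
For a standard normal $Z$, let
\[
\widetilde H(y)=E_Z\,H\big(p_0+\ip gy+i\sigma|y|Z\big),\qquad
\widehat S=E_A[\widetilde H(y)\,y]-c\,\Omega g .
\]
The function $H$ is entire. By (\ref{H}), a Taylor polynomial of degree
${\rm poly}(n)$ computes $\widetilde H$ within $n^{-10}$ whenever
$|g|\le n^4$. This error and the rounding of $c$ are negligible below.
Expansion about $p$ gives
\[
\widetilde H(y)=\sum_{j\ge0}\frac{H^{(j)}(p)}{j!}(\sigma|y|)^j\,
{\rm He}_j\big(\ip\xi y/|y|\big),
\]
where ${\rm He}_j$ are the monic Hermite polynomials. By their
orthogonality, $E|\widehat S-S|^2=\sum_{j\ge1}R_j$, where
\begin{align*}
R_1&=\sigma^2\big\|E_A[H'(p)(yy^T-\Omega)]\big\|_F^2,\\
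R_j&=\frac{\sigma^{2j}}{j!}\,
E\big[H^{(j)}(p)H^{(j)}(p')\ip y{y'}^{j+1}\big]\qquad(j\ge2).
\end{align*}
Here $y,y'$ are independent points of $A$, and $p'=p(y')$.

By (R1) and (\ref{H}), $R_1=\Ot(\mu\Gamma/s)$. Next,
$R_2=\frac12\sigma^4\sum_l\|E_A[H''(p)y_l\,yy^T]\|_F^2$. Applying (R1) to
each function $H''(p)y_l$ gives
\[
R_2\le\sigma^4\Big(\frac ns\,E_A[H''(p)^2|y|^2]
+|E_A[H''(p)y]|^2\,\|\Omega\|_F^2\Big)=\Ot(\mu\Gamma^2/s).
\]
For the remaining terms, put $\lambda=(2J\sigma)^2$. Then
\[
\sum_{j\ge3}R_j\le\lambda^3\,
E\big[\varphi(p)\varphi(p')\ip y{y'}^4e^{\lambda|\ip y{y'}|}\big].
\]
Let $t_1=n\log n/\sqrt s$. Since $s\ge\sqrt n\log^{-2b}n$, we have
$\lambda t_1\le1$ for large $b'$. By (R2), $|\ip y{y'}|\ge lt_1$ has
probability at most $2e^{-l^2\log^2n}$ for every $l\ge1$. So the pairs with
$|\ip y{y'}|>t_1$ contribute at most $n^{-10}$. By (R1), the other pairs
contribute at most
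\[
e\lambda^3t_1^2\,\big\|E_A[\varphi(p)yy^T]\big\|_F^2
\le2e\lambda^3t_1^2\,n(\mu^2+\mu/s)=\Ot(\mu^2\Gamma^3/s),
\]
where we used $\mu s\ge1$. The hidden logarithms do not depend on $b'$. The
hypotheses give $\Gamma^2/s\le\log^{2b-2b'}n$ and
$\mu\Gamma^3/s\le\log^{b-3b'}n$. Markov's inequality completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.enrich}}

{\it A heavy direction.} Minimize $E_C[(1-\omega)1_T]$ over weights
$\omega\in[0,1]^T$ subject to $E_C[\omega1_Txx^T]\preceq(\eta/16)I$. The
minimum exceeds $m_0/2$, since otherwise deleting $\{\omega<1/2\}$ would
show that $T$ is nearly light. By semi-definite duality, there is
$Y\succeq0$ with
\[
\Xi:=E_C[1_T\min(1,x^TYx)]>m_0/2+(\eta/16)\,\tr Y .
\]
Integrating over levels, we find $\lambda\in[m_0/4,1]$ for which
$\lambda\Pr_C(T\cap\{x^TYx\ge\lambda\})$ is at least a constant times
$\Xi/\log n$. Let $f\sim N(0,Y)$. For each point of this set, with
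probability at least $1/10$, both $\ip fx\ge\sqrt\lambda$ and
$|f|^2\le20\,\tr Y$ hold. Fixing a suitable $f$ and normalizing it, we get a
unit vector $f$, a number $\theta>0$, and a set $T_0\subseteq T$ of measure
$m$, such that
\[
\ip fx\ge\theta\ \mbox{ on }T_0,\qquad m\ge\beta m_0,\qquad
m\theta^2\ge\beta .
\]
Here $\beta$ is a positive absolute constant divided by $\log n$.

{\it Regularization.} For $i=0,1,\ldots$, split the current cell by
Lemma~\ref{lem.regular} with $s=n^{3/4}2^im$. Stop as soon as the resulting
cell $A$ has $m_A:=\Pr_A(T_0)\le2^im$. By Markov's inequality, stage
$i\ge1$ is reached with probability at most $2^{1-i}$. There are
$O(\log n)$ stages, so the expected cost is $\Ot(n^{3/4}m)$. The final cell
is $s$-regular with $s\ge n^{3/4}m_A$, and $Em_A=m$.

Let $s_A=1+E_A\ip fx^2$, so that $Es_A\le3$. Call $A$ {\it good} if
$m_A\ge ms_A/6$. Then $\Pr(X\in T_0,\ A\mbox{ is good})\ge m/2$. Fix a large
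constant $C_2$. If $A$ is not good, or if $m_A\ge\log^{-C_2}n$, the run ends
with $U=A$.

{\it The other good cells.} In these cells,
$\theta^2\ge\beta s_A/(6m_A)\ge4s_A$, and so $|\ip fa|\le\theta/2$. Let
$h=E_A[y\,|\,T_0]$. Then $\ip{(I+\Sigma)^{1/2}f}h\ge\theta/2$, which gives
\[
|h|^2\ge\theta^2/(4s_A)\ge\beta/(24m_A).
\]
The function $\zeta=\ip hy/|h|^2$ has mean $1$ on $T_0\cap A$, and
$E_A\zeta^2\le24m_A/\beta$. Apply Lemma~\ref{lem.stein} to $p=32\zeta-8$.
Since $p\le-4$ unless $\zeta>1/8$, we may take $\mu$ to be a constant
multiple of $m_A/\beta$, and $b=3$. The cost is $\Ot(n^{3/4}m_A)$, and
$|\widehat S-S|\le m_A|h|/8$.

We have $E_A[\zeta1_{\{\zeta\ge1/2\}}]\ge m_A/2$. Also $H(p)\ge1-n^{-10}$
when $\zeta\ge1/2$, and $H(p)\le n^{-10}$ when $\zeta\le1/8$. Hence, for
large $C_2$,
\[
\frac{\ip Sh}{|h|^2}=E_A[H(p)\zeta]-32c\,E_A\zeta^2
\ge\frac{m_A}3-\Ot(m_A^2)\ge\frac{m_A}4 .
\]
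Moreover, $|S|\le(E_AH(p)^2)^{1/2}+32c/|h|=\Ot(\sqrt{m_A})$. Thus the known
function $\ip{\widehat S}y/|\widehat S|$ has mean at least
$\theta'=\Omt(m_A^{-1/2})$ on $T_0\cap A$, and second moment at most $1$ on
$A$. The guide names $\theta'$ as a power of $2$.

Split according to whether this function is at least $\theta'/2$. By
Chebyshev's inequality, the upper part has $\Pr_A$-measure $\Ot(m_A)$. By
the Paley--Zygmund inequality, it contains at least a fraction
$\theta'^2m_A/4=\Omt(1)$ of $T_0\cap A$. So $T$ has proportion $\Omt(1)$ in
the upper part.

For a suitable $t_0=\Omt(1)$, we conclude that $u=\Omt(m)$. The total
expected cost is $\Ot(n^{3/4}m)$, and $m\ge\beta n^{-1/4}$. \qed

\subsection{Proof of Proposition~\ref{prop.sep}}

Put $\beta=\alpha t_0/(C_3\log n)$, for a large constant $C_3$. Write
$w=w_K+w'$ with $w_K\in K$ and $|w'|\le C_0$. Let $R=C_0\sqrt n+2$.

{\it Searching the envelope.} Cover the line by the two closed rays outside
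$(-R,R)$ and by $O(nR)$ closed intervals of length at most $1/n$. For each
$x$, let $I_x$ be a member of this cover that contains $\ip{w_K}x$. The sets
$\{x:\ip zx\notin I_x\}$, for $z\in K$, have VC dimension $O(n)$. Draw
$\Ot(n/\beta)$ points from $U$. By (F3), with probability at least $1/2$,
every $z\in K$ that satisfies $\ip zx\in I_x$ on these points does so on all
but a fraction $\beta$ of $U$.

These constraints define a polyhedron in $K$, which contains $w_K$. Its
point $z$ of least norm is the least-norm solution of at most $\dim K$ tight
constraints. The guide names them at cost $\Ot(n^{3/4})$. Call $x$ {\it
exceptional} if $\ip zx\notin I_x$.

Split $U$ according to the member of the cover that contains $\ip zx$. On
each part, let $b_0\in[-R,R]$ be an endpoint of that member, and put
\[
\bar p(x)=b_0+\ip{w'}x,\qquad \ell=\bar p/(2R).
\]
Let $x$ be a point that is not exceptional. If $|\ip{w_K}x|\le R$, then
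$|\bar p-\ip wx|\le2/n$. Otherwise, $\bar p$ and $\ip wx$ have the same sign
and $|\bar p|\ge1$. So, outside the exceptional set,
\begin{equation}\label{surrogate}
x\in T\ \Rightarrow\ |\bar p|\ge1/2,\qquad
|\bar p|>2/n\ \Rightarrow\ \sgn\bar p=\sgn\ip wx .
\end{equation}

{\it Separating the remaining scales.} We run one stage for each
$\theta=2R,R,R/2,\ldots$ with $\theta\ge\sqrt{t_0}/4$. At the start of each
stage we maintain
\begin{equation}\label{moment}
E\big[\bar p(X)^2\,1_{\{\mbox{\scriptsize not yet accepted}\}}\big]\le\theta^2 ,
\end{equation}
which holds initially. Let $\Lambda=\beta^{-5/2}\log^{C_4}n$, for a large
constant $C_4$. A stage first applies Lemma~\ref{lem.regular} with
$s=n^{3/4}$. In the resulting cell $A$, there are three cases.

(i) If $E_A\bar p^2>\theta^2/\beta$, accept $A$. By (\ref{moment}), this
case has probability at most $\beta$.

(ii) Otherwise, if $\Pr_A(|\bar p|\le\theta/(2J\Lambda))<\beta$, accept $A$.

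(iii) In the remaining case, write $\bar p=\bar p(a)+\ip{v'}y$, where
$v'=(I+\Sigma)^{1/2}w'$. Then
\[
|v'|\le B_0:=(C_0^2+\theta^2/\beta)^{1/2}=\Ot(\theta/\sqrt\beta).
\]
The guide names $p_0$ within $1/(2J)$ of $\Lambda\bar p(a)/\theta$. Apply
Lemma~\ref{lem.stein} with $v=\Lambda v'/\theta$, $\mu=1$ and $b=0$. The
cost is $\Ot(n^{3/4}\Lambda^2/\beta)=\Ot(n^{3/4}\alpha^{-6})$.

Since (ii) fails, (\ref{H}) gives $c\ge\beta/7$. The first term of
(\ref{stein}) has norm at most $1$. Therefore, dividing $\widehat S$ by the
known approximation to $-c\Lambda/\theta$ gives a vector $z'$ with
\[
|z'-\Omega v'|\le\delta_0:=15\,\theta/(\Lambda\beta).
\]
Let $q=(\Omega+(\delta_0/B_0)I)^{-1}z'$. For $t\ge0$ and $\lambda>0$ we
have $\sqrt t/(t+\lambda)\le1/(2\sqrt\lambda)$. It follows that
\[
|\Omega^{1/2}(q-v')|^2\le\delta_0B_0=\Ot\big(\theta^2/(\Lambda\beta^{3/2})\big).
\]
For large $C_4$, the known function $\widehat p=\theta p_0/\Lambda+\ip qy$
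thus satisfies $E_A(\widehat p-\bar p)^2\le\beta\theta^2/100$.

Split $A$, and accept the part where $|\widehat p|\ge\theta/4$. The points of
this part with $|\bar p|<\theta/8$ have $\Pr_A$-measure at most $\beta$. The
other part contributes at most $(\theta/4+\theta/10)^2\le(\theta/2)^2$ to
$E_A\bar p^2$. This gives (\ref{moment}) with $\theta/2$ in place of
$\theta$.

{\it Conclusion.} After the last stage, (\ref{moment}) holds with
$\theta^2<t_0/16$. So the probability that $X$ is not accepted and
$|\bar p(X)|\ge1/2$ is at most $t_0/4$. By (\ref{surrogate}), the
probability of acceptance is at least $t_0-\beta-t_0/4\ge t_0/2$.

There are $O(\log n)$ stages. Hence, outside an event of probability
$O(\beta\log n)\le\alpha t_0/2$, an accepted point is not exceptional and
satisfies $|\bar p|\ge\sqrt{t_0}/(8J\Lambda)$. This number is
$\Omt(\alpha^{5/2})$, and it exceeds $2/n$. By (\ref{surrogate}), such a
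point has $\ell(X)\,\sgn\ip wX\ge\gamma$, with
$\gamma=\sqrt{t_0}/(16J\Lambda R)$. \qed

\section{Discussion}\label{sec.discussion}

We have shown that functions of halfspaces can be learned agnostically in
subexponential time, with no condition on the inputs or on the weights. The
scale of the weights is handled entirely by the envelope subspace. Once the
envelope has been searched, only $O(\log n)$ scales remain.

The exponent $3/4$ comes from two balances. The envelope costs about $nm_0$,
while Lemma~\ref{lem.stein} detects a set of measure $m$ at cost about
$n^{3/4}m$ only when $m$ is at least about $n^{-1/4}$. For a set of constant
measure, the lemma balances the cost $n/\Gamma$ of a guess against the
entropy $\Gamma^3$ of a regular partition. Our bound does not reach the
exponent $1/2$ that is known for noiseless labels, and it would be
interesting to know whether that exponent is attainable for arbitrary real
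inputs and arbitrary labels. We have not optimized the power of
$k/\epsilon$, and we have counted real operations without studying their bit
complexity.

\begin{center}
{\Large \textbf{References}}
\end{center}

\begin{description}
\item Alman, J., Patel, S., and Servedio, R. A. (2026). Learning functions
of halfspaces. {\it Proceedings of STOC}, 1581-1591. arXiv:2603.08700.
\item Bhatia, K., Jain, P., and Kar, P. (2015). Robust regression via hard
thresholding. {\it Advances in Neural Information Processing Systems}, 28.
\item Blanchard, G., Kawanabe, M., Sugiyama, M., Spokoiny, V., and M\"uller,
K.-R. (2006). In search of non-Gaussian components of a high-dimensional
distribution. {\it Journal of Machine Learning Research}, 7, 247-282.
\item Blumer, A., Ehrenfeucht, A., Haussler, D., and Warmuth, M. K. (1989).
Learnability and the Vapnik--Chervonenkis dimension. {\it Journal of the
ACM}, 36, 929-965.
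\item Cheng, Y., Diakonikolas, I., and Ge, R. (2019). High-dimensional
robust mean estimation in nearly-linear time. {\it Proceedings of SODA}.
\item Daniely, A. (2015). A PTAS for agnostically learning halfspaces. {\it
Proceedings of COLT}. arXiv:1410.7050.
\item Daniely, A. (2016). Complexity theoretic limitations on learning
halfspaces. {\it Proceedings of STOC}. arXiv:1505.05800.
\item Diakonikolas, I., Gopalan, P., Jaiswal, R., Servedio, R. A., and
Viola, E. (2010). Bounded independence fools halfspaces. {\it SIAM Journal
on Computing}, 39, 3441-3462.
\item Diakonikolas, I., Tzamos, C., and Kane, D. M. (2023). A strongly
polynomial algorithm for approximate Forster transforms and its application
to halfspace learning. {\it Proceedings of STOC}. arXiv:2212.03008.
\item Eldan, R. (2020). Taming correlations through entropy-efficient
measure decompositions with applications to mean-field approximation. {\it
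Probability Theory and Related Fields}, 176, 737-755.
\item Esfandiari, H., and Hajiaghayi, M. (2026). Subexponential-time
agnostic learning of halfspace compositions. arXiv:2612.42369.
\item Haussler, D., and Welzl, E. (1987). $\epsilon$-nets and simplex range
queries. {\it Discrete \& Computational Geometry}, 2, 127-151.
\item Kalai, A. T., Klivans, A. R., Mansour, Y., and Servedio, R. A. (2008).
Agnostically learning halfspaces. {\it SIAM Journal on Computing}, 37,
1777-1805.
\item Kearns, M. J., Schapire, R. E., and Sellie, L. M. (1994). Toward
efficient agnostic learning. {\it Machine Learning}, 17, 115-141.
\item Lu, S. (2026). Learning intersections of two halfspaces.
arXiv:2612.19653.
\item Shalev-Shwartz, S., Shamir, O., and Sridharan, K. (2011). Learning
kernel-based halfspaces with the 0-1 loss. {\it SIAM Journal on Computing},
40, 1623-1646.
\item Sherstov, A. A. (2013). Optimal bounds for sign-representing the
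intersection of two halfspaces by polynomials. {\it Combinatorica}, 33,
73-96.
\item Stefanski, L. A. (1989). Unbiased estimation of a nonlinear function
of a normal mean with application to measurement error models. {\it
Communications in Statistics, Theory and Methods}, 18, 4335-4358.
\item Tiegel, S. (2023). Hardness of agnostically learning halfspaces from
worst-case lattice problems. {\it Proceedings of COLT}.
\item Tropp, J. A. (2012). User-friendly tail bounds for sums of random
matrices. {\it Foundations of Computational Mathematics}, 12, 389-434.
\end{description}

\end{document}
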